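\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\er}{\mathfrak e}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title[A stable magnetostrophic dynamo]{A stable self-sustained dynamo for the magnetostrophic equations with zero or small viscosity}
\author{Claude}
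\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a rotating conducting fluid without inertia, driven only by a steady heat source and with no imposed magnetic field. At viscosity $\nu=0$ this is Taylor's magnetostrophic model of the geodynamo. In a periodic box we construct heat sources for which the model has an exponentially stable steady state with nonzero magnetic field. A relatively open set of data satisfying Taylor's constraint generates unique global solutions that converge to this state. The source can be chosen so that a weak initial field is amplified by any prescribed factor before it saturates. These results hold uniformly for small $\nu\ge0$, and the limit $\nu\to0$ is uniform for all time. The large scale field obeys an explicit nonlinear mean field equation, which we derive with an error bound independent of time and viscosity.
\end{abstract}

\maketitle

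\section{Introduction}

The magneto-geostrophic (MG) equation of Moffatt and Loper \cite{ML94} describes buoyant eddies in the Earth's core in the presence of a uniform magnetic field that is given in advance. In the scenario outlined by Moffatt \cite{M08}, the eddies themselves maintain the large scale field through an $\alpha$-effect, in a balance of Coriolis, Lorentz and buoyancy forces where viscosity and inertia play no part. The purpose of this paper is to prove that a dynamo of this kind exists and is an attractor.

We start from the magnetohydrodynamic (MHD) system (1.1)--(1.4) of Friedlander and Suen \cite{FS18}. As there, we set the Rossby number to zero. We remove the imposed field, and we keep the terms multiplied by the magnetic Reynolds number $R_m$. With $B=R_m^{1/2}b$ and $\eta=R_m^{-1}$ the equations are
\begin{align}
e_3\times u&=-\nabla P+B\cdot\nabla B+\theta e_3+\nu\Delta u,\label{m1}\\
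\partial_tB+u\cdot\nabla B-B\cdot\nabla u&=\eta\Delta B,\label{m2}\\
\partial_t\theta+u\cdot\nabla\theta&=\kappa\Delta\theta+S,\label{m3}\\
\nabla\cdot u&=0,\quad\nabla\cdot B=0.\label{m4}
\end{align}
Here $u$ is the velocity, $B$ the magnetic field, $\theta$ the temperature and $S=S(x)$ the heat source. The diffusivities $\eta,\kappa$ are positive, and $\nu\ge0$ is the viscosity (the Ekman number). We work on
\[
\Omega_N=(\mathbb R/\tfrac{2\pi}N\mathbb Z)^2\times(\mathbb R/2\pi\mathbb Z),\qquad N\in\mathbb N,
\]
so our solutions are also solutions on $\mathbb T^3$. All fields have zero mean. In particular, no part of $B$ is protected from ohmic decay.

When $\nu=0$, \eqref{m1}--\eqref{m4} is the model of Taylor \cite{T63}. Equation \eqref{m1} then says nothing about the geostrophic (that is, $x_3$-independent) part of $u$. Instead it imposes \emph{Taylor's constraint}
\begin{equation}\label{taylor}
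\int_0^{2\pi}(B\cdot\nabla B+\theta e_3)\,dx_3\quad\text{is a gradient.}
\end{equation}
The limit $\nu\to0$ is singular. For $\nu>0$ the velocity is one derivative smoother than $B$, whereas for $\nu=0$ it is two derivatives rougher.

With an imposed field, and for $R_m=0$, the theory is well developed. Friedlander and Vicol proved global regularity for the inviscid MG equation \cite{FV11a}. They also found a dynamo-type instability \cite{FV11b}; see the survey \cite{FRV14}. Friedlander and Suen \cite{FS18} treated the limit $\nu\to0$ and the global attractors. In that model the magnetic perturbation is a linear function of $\theta$ and disappears with the imposed field.

Without an imposed field, convective dynamos with small positive viscosity have been studied by formal asymptotics \cite{CS72,S74,CJTA15} and by computation \cite{JR00}. Wu and Roberts \cite{WR15} computed inviscid dynamos of axisymmetric mean field type. Rigorous results on dynamo action concern prescribed flows, from \cite{R70} to the recent fast dynamo \cite{CSV26}, or instabilities of MHD flows driven by a body force \cite{G05}. Weak solutions of a viscous model of the core are constructed in \cite{BSW26}. For Taylor's model, Gallagher and G\'erard-Varet \cite{GG16} proved well-posedness of a class of linearizations, and Arslan and Grayer \cite{AG26} obtained necessary conditions for dynamo action. We know of no result in the literature that gives a stable dynamo for this model, or one whose stability is uniform as $\nu\to0$.

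By a \emph{strong solution} we mean one with $(B,\theta)\in L^\infty_tH^8\cap W^{1,\infty}_tH^5$ and $u\in L^\infty_tH^6$, locally in $t\ge0$. Initial data are prescribed for $(B,\theta)$, with $B$ divergence free. Our results are the following.

\begin{theorem}[Existence of an attracting dynamo]\label{T1}
Let $\eta,\kappa>0$ and $M\ge1$. For every sufficiently large $N$ there are a trigonometric polynomial $S$ on $\Omega_N$ and constants $\nu_0,c,C>0$ with the following property. For each $\nu\in[0,\nu_0]$ there are a steady solution $(u^\nu_\infty,B^\nu_\infty,\theta^\nu_\infty)$ of \eqref{m1}--\eqref{m4} with $\|B^\nu_\infty\|_{L^2}\ge c$, and a set $\cU^\nu\subset H^9$ of initial data, such that:
\begin{enumerate}
\item[(a)] $\cU^\nu$ contains $(B^\nu_\infty,\theta^\nu_\infty)$. It is open if $\nu>0$, and it is relatively open in the set of data satisfying \eqref{taylor} if $\nu=0$.
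\item[(b)] Every datum in $\cU^\nu$ generates a unique global strong solution. It satisfies
\begin{multline}\label{decay}
\|(B,\theta)(t)-(B^\nu_\infty,\theta^\nu_\infty)\|_{H^5}\\
\le Ce^{-ct}\big(\|(B,\theta)(0)-(B^\nu_\infty,\theta^\nu_\infty)\|_{H^5}+\nu^{1/2}\|u(0)-u^\nu_\infty\|_{H^4}\big),
\end{multline}
where the last term is absent if $\nu=0$. Also $\|u(t)-u^\nu_\infty\|_{H^4}\le Ce^{-ct}$ for a.e.\ $t$.
\item[(c)] On a nonempty relatively open subset of $\cU^\nu$ we have $\|B^\nu_\infty\|_{L^2}\ge M\|B(0)\|_{L^2}$.
\end{enumerate}
The same holds for every smooth mean zero source in an $H^8$-neighbourhood of $S$.
\end{theorem}

The sets $\cU^\nu$ are explicit (Definition~\ref{data}). They are given by bounds on $(B,\theta)(0)$ and, if $\nu>0$, on the initial geostrophic velocity, with radii independent of $\nu$.

\begin{theorem}[Convergence for all time as $\nu\to0$]\label{T2}
As $\nu\to0$, the steady states converge in $H^5$ to $(u^0_\infty,B^0_\infty,\theta^0_\infty)$. If data in $\cU^\nu$ converge in $L^2$ to a datum in $\cU^0$, then the corresponding solutions satisfy
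\[
\lim_{\nu\to0}\ \sup_{t\ge0}\|(B^\nu,\theta^\nu)(t)-(B^0,\theta^0)(t)\|_{H^5}=0.
\]
\end{theorem}

\begin{theorem}[The mean field law]\label{T3}
Every solution in Theorem~\ref{T1} satisfies
\[
\sup_{t\ge0,\ x\in\Omega_N}\big|\eta^{-1/2}N^{5/8}B(t,x)-\beta^0(\eta t,x_3)\big|\le C'N^{-1/12},
\]
where $C'$ is independent of $N$ and $\nu$, and $\beta^0$ is one of the two solutions of the mean field equation \eqref{MF} described in Proposition~\ref{mf}.
\end{theorem}

\begin{remark}
In the saturated state the ohmic dissipation is bounded below and the viscous dissipation is $O(\nu)$. The theorems have the following limitations. The source is specially designed, and its vertical mean is not zero. Perturbations have the periods of $\Omega_N$. The ratio $|B|^2/\eta$ (the Elsasser number) is of order $N^{-5/4}$, so it is small, although it does not tend to zero with $\nu$. Walls and inertia are not treated.
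\end{remark}

The construction uses several classical ideas. Thin convective columns with a horizontal mean field that turns with height are the geometry of Childress and Soward \cite{CS72}. The computation of the $\alpha$-effect by separation of scales follows \cite{R70}. Recovering the geostrophic flow by differentiating \eqref{taylor} in time is due to Taylor \cite{T63}, and the role of this flow in saturation was recognized by Malkus and Proctor \cite{MP75}. We add two ingredients. The first is a source for which the nonlinear mean field equation has an explicit equilibrium with computable spectrum. The second is an energy estimate for the full system that loses no derivatives and is uniform in $N$, $\nu$ and time.

Section~\ref{S2} contains the scaling and two elementary lemmas. In Section~\ref{S3} we define the source and analyse the mean field equation. In Section~\ref{S4} we prove the uniform estimate, and in Section~\ref{S5} we deduce the three theorems.

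\section{Preliminaries and notations}\label{S2}

\subsection{The rescaled equations}
Put
\[
\e=N^{-1},\quad\delta=\e^{1/2},\quad\sigma=\e^{1/4},\quad\rho=\sigma^{1/4},\quad q=\kappa/\eta,\quad\mu=\nu N^{13/4}.
\]
We take $\nu_0=N^{-7/2}$, so that $0\le\mu\le\sigma$. We use the coordinates $y=N(x_1,x_2)$ and $z=x_3$ on $\mathbb T^3$, and we rename $\eta N^2t$ as $t$. The slow time $\tau=\e^2t$ is then $\eta$ times the original time. Let
\[
u=\eta N^{1/2}v,\qquad B=\eta^{1/2}N^{-5/8}H,\qquad\theta=\eta N^{-1/2}\vt,\qquad S=-\kappa\eta N^{-1/2}\Delta_x\vt_S,
\]
where $\vt_S$ is defined in \eqref{source}. From now on
\[
\nabla=(\partial_{y_1},\partial_{y_2},\e\partial_z),\qquad\Delta=\Delta_y+\e^2\partial_z^2,
\]
and divergences and gradients refer to this $\nabla$. A prime denotes $\partial_z$. The average of $f$ in $y$ is $\overline f$, and $\Pi f=f-\overline f$. The average in $z$ is $\av f$, and $f^\circ=f-\av f$. We write $\mathbb P$ for the orthogonal projection onto divergence free fields of zero mean, and $\Q F=\mathbb P\av F$.

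Decompose
\[
H=\beta(z)+\delta b,\qquad\vt=\vt_S+\sigma T+\sigma\e^{-1}\Theta(z),\qquad\overline b=0,\quad\overline T=0.
\]
By \eqref{m4} and the mean zero condition, $\beta_3=\overline{v_3}=0$ and $\av\beta=\av\Theta=0$. For $U=(v,b,T,\beta,\Theta)$ the system becomes
\begin{align}
(\e\sigma)^{-1}e_3\times v+\nabla p-\mu\Delta v&=\mathfrak F(U):=H\cdot\nabla b+\e b_3\beta'+(\sigma^{-1}\vt_S+T)e_3,\label{r1}\\
\partial_tb-\Delta b&=\Pi(H\cdot\nabla v-v\cdot\nabla H),\label{r2}\\
\partial_tT-q\Delta T&=-\Pi\big(v\cdot\nabla(\sigma\vt_S+\delta T)+\delta v_3\Theta'\big),\label{r3}\\
\partial_\tau\beta-\beta''&=e_3\times(\overline{v\times b})',\label{r4}\\
\partial_\tau\Theta-q\Theta''&=-\big(\overline{v_3(\sigma\vt_S+\delta T)}\big)'.\label{r5}
\end{align}
The buoyancy due to $\Theta$ has been absorbed into $p$.

\subsection{Norms}
Let $(f,g)_s=\sum_{|j|\le s}(\partial^jf,\partial^jg)_{L^2}$ and $\|f\|_s^2=(f,f)_s$. Here $\partial^j$ are the ordinary derivatives in $(y,z)$, without factors of $\e$. Define
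\[
\|f\|_{s,-}=\|f\|_{s-1}+\|\partial_zf\|_{s-1},\qquad\|f\|_{s,+}=\|f\|_s+\|\nabla_yf\|_s,\qquad\|f\|_{s,*}=\|(-\Delta)^{-1/2}\Pi f\|_s .
\]
The notation $\lesssim$ hides constants independent of $N$, $\mu$ and $t$. The integer $N$ is always assumed large. Plancherel's theorem gives
\begin{equation}\label{dual}
|(f,g)_s|\lesssim\|f\|_{s,+}\|g\|_{s,-},\qquad\|\overline f\|_s\lesssim\|f\|_{s,-},\qquad\|\Pi f\|_{s,+}\lesssim\|\nabla f\|_s,
\end{equation}
\begin{equation}\label{star}
\|\Pi f\|_{s-1}\lesssim\|f\|_{s,*}\lesssim\min\{\|f\|_{s,-},\ \e^{-1}\|f\|_{s-1}\}.
\end{equation}
We use Moser's inequality
\begin{equation}\label{moser}
\|\partial^if\,\partial^jg\|_0\lesssim\|f\|_{L^\infty}\|g\|_m+\|f\|_m\|g\|_{L^\infty},\qquad|i|+|j|\le m.
\end{equation}
It implies, for $s\ge5$ and either choice of sign,
\begin{equation}\label{tame}
\|fg\|_{s,\pm}\lesssim\|f\|_{s,\pm}\|g\|_3+\|f\|_3\|g\|_{s,\pm}\lesssim\|f\|_{s,\pm}\|g\|_{s,\pm}.
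\end{equation}

\begin{lemma}\label{cor}
Let $V=\mathbb PV$ solve $(\e\sigma)^{-1}e_3\times V+\nabla p-\mu\Delta V=F$ with $\mu\ge0$. Then
\[
-\mu\Delta\av V=\Q F,\qquad\|V^\circ\|_{s,-}\lesssim\sigma\|F\|_s.
\]
\end{lemma}
\begin{proof}
For a Fourier mode $(k,n)\in\mathbb Z^2\times\mathbb Z$ let $\xi=(k,\e n)\neq0$. On $\xi^\perp$ the operator $\mathbb P(e_3\times\cdot)$ is skew, with eigenvalues $\pm i\e n/|\xi|$. For $n=0$ it vanishes, which gives the identity. For $n\ne0$ we get $|n||\widehat V|\le\sigma|\xi||\widehat F|$ for every $\mu\ge0$, which gives the estimate.
\end{proof}

\begin{lemma}\label{comm}
If $\nabla\cdot H=0$ and $s\ge5$, then
\[
|(H\cdot\nabla A,V)_s+(H\cdot\nabla V,A)_s|\lesssim\|H\|_4\|V\|_{s,-}\|\nabla A\|_s+\|H\|_{s,+}\big(\|V\|_4\|\nabla A\|_s+\|\nabla A\|_3\|V\|_{s,-}\big).
\]
For $s=0$ the left side vanishes.
\end{lemma}
\begin{proof}
The terms in which no derivative falls on $H$ cancel. The others are
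\[
(\partial^iH\cdot\nabla\partial^{j-i}V,\partial^jA)_0\quad\text{and}\quad(\partial^iH\cdot\nabla\partial^{j-i}A,\partial^jV)_0,\qquad0\ne i\le j,\ |j|\le s.
\]
In the first, move $\nabla$ onto $\partial^jA$. In the second, $\|\partial^jV\|_0\lesssim\|V\|_{s,-}$ unless $\partial^j$ consists of $s$ derivatives in $y$. In that case move one of them to the other factor. Now apply \eqref{moser} with $m=s-1$ to the pairs $(\partial H,V)$, $(\partial H,\nabla A)$, $(\partial\nabla_yH,\nabla A)$ and $(\partial H,\nabla_y\nabla A)$.
\end{proof}

We also use the standard theory of $\dot w+\mathcal Aw=f(w)$, where $\mathcal A$ is positive self-adjoint with compact resolvent and $f$ is smooth from an open subset of $D(\mathcal A^{1/2})$ to the base space \cite[Chapters 3 and 5]{H81}. Solutions exist locally and depend continuously on data and parameters. An equilibrium whose linearization has spectrum in $\{\operatorname{Re}\lambda<0\}$ attracts a neighbourhood exponentially. The neighbourhood and the rate can be kept fixed under small changes of parameters.

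\section{The mean field equation}\label{S3}

\subsection{The heat source and the small scale flow}
Let $\mathcal K=\{(1,0),(1,1),(0,1),(-1,1)\}$. For $k\in\mathcal K$ write $\hat k=k/|k|=(\cos\varphi_k,\sin\varphi_k)$ and $k^\perp=e_3\times k$. With a small parameter $\gamma>0$ put
\[
f_k(z)=75\cos(8z+2\varphi_k)-\gamma\cos10z,
\]
\begin{equation}\label{source}
\vt_S=\vt^{(0)}+\sigma\vt^{(1)}+\sigma^2\vt^{(2)},\qquad\vt^{(0)}=\sum_{k\in\mathcal K}f_k'\cos(k\cdot y),\qquad\vt^{(1)}=\frac14\sum_{k\in\mathcal K}\cos(k\cdot y).
\end{equation}
The source of Theorem~\ref{T1} corresponds to $\vt^{(2)}=0$. We allow any smooth mean zero $\vt^{(2)}$ with $\|\vt^{(2)}\|_{10}\le1$, which accounts for the last sentence of that theorem.

For a horizontal field $\beta(z)$ let $d_k=(\beta\cdot\hat k)^2$. If $\av{d_k}>0$ for all $k\in\mathcal K$, define $\psi_k=f_k-\av{f_kd_k}/\av{d_k}$ and
\[
v[\beta]=\sum_{k\in\mathcal K}v_k,\qquad v_k=-\psi_kk^\perp\sin(k\cdot y)+\frac{\cos(k\cdot y)}{4\av{d_k}}e_3,\qquad b[\beta]=(-\Delta_y)^{-1}(\beta\cdot\nabla v[\beta]).
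\]

\begin{lemma}\label{cell}
The field $v[\beta]$ is divergence free, and $(\e\sigma)^{-1}e_3\times v[\beta]-\sigma^{-1}\vt^{(0)}e_3$ is a gradient. Moreover
\[
\Q\big(\beta\cdot\nabla b[\beta]+\vt^{(1)}e_3\big)=0,\qquad\overline{v[\beta]\times b[\beta]}=E[\beta]:=\frac14\sum_{k\in\mathcal K}\frac{\psi_k}{\av{d_k}}(\beta\cdot\hat k)\hat k.
\]
\end{lemma}
\begin{proof}
Let $\Psi=\sum\psi_k\cos(k\cdot y)$. The horizontal part of $v[\beta]$ is $e_3\times\nabla\Psi$, and the vertical part is independent of $z$. Hence $\nabla\cdot v[\beta]=0$ and $e_3\times v[\beta]=-\nabla\Psi+\e\vt^{(0)}e_3$. Next, $\beta\cdot\nabla b[\beta]=-\sum d_kv_k$. Its average in $z$ is $-\vt^{(1)}e_3$, because $\av{d_k\psi_k}=0$. Finally
\[
b[\beta]=-\sum_{k\in\mathcal K}\frac{\beta\cdot k}{|k|^2}\Big(\psi_kk^\perp\cos(k\cdot y)+\frac{\sin(k\cdot y)}{4\av{d_k}}e_3\Big).
\]
The formula for $E$ follows from $k^\perp\times e_3=k$ and the orthogonality of different modes.
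\end{proof}

Substituting into \eqref{r4} gives the \emph{mean field equation}
\begin{equation}\label{MF}
\partial_\tau\beta=\beta''+e_3\times(E[\beta])',\qquad\av\beta=0.
\end{equation}

\subsection{Growth and saturation}
We identify horizontal vectors with complex numbers. Write $\omega_n=e^{inz}$, let $*$ denote complex conjugation, and put $(f,g)=\operatorname{Re}\av{f^*g}$. Let
\[
\beta_\sharp=3\omega_1+\omega_{-9}.
\]

\begin{proposition}\label{mf}
Let $\ell>0$. For all sufficiently small $\gamma>0$ the following hold.
\begin{enumerate}
\item[(i)] Equation \eqref{MF} has a smooth equilibrium $\beta_\infty=\beta_\sharp+O(\gamma)$. Its linearization $\cL$ has spectrum in $\{\operatorname{Re}\lambda\le-c\}$ for some $c>0$.
\item[(ii)] The solution $\beta_\ell$ of \eqref{MF} with $\beta_\ell(0)=\ell\beta_\sharp$ is global and converges exponentially to $\beta_\infty$ in every $H^j$.
\item[(iii)] For $\beta^0=\beta_\ell$ and for $\beta^0\equiv\beta_\infty$ we have, with some $c>0$,
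\begin{equation}\label{nondeg}
\av{(\beta^0(\tau)\cdot k)^2}\ge c|k|^2\qquad\text{for all }k\in\mathbb R^2,\ \tau\ge0.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathsf n=-i\partial_z$. On mean zero functions, \eqref{MF} reads $\partial_\tau\beta=-\mathsf n\operatorname{grad}\cF(\beta)$, where
\[
\cF(\beta)=\frac12(\mathsf n\beta,\beta)+\frac18\sum_{k\in\mathcal K}\frac{\av{f_kd_k}}{\av{d_k}}=:\cF_0(\beta)+\gamma\cF_1(\beta).
\]
The numbers $\zeta_k=e^{2i\varphi_k}$ are the fourth roots of unity. Put
\[
\beta_k=2(\beta\cdot\hat k)\hat k=\beta+\zeta_k\beta^*,\qquad D_k=2d_k=|\beta|^2+\operatorname{Re}(\zeta_k^*\beta^2),\qquad\alpha_k=\psi_k/\av{D_k}.
\]
Then $E[\beta]=\frac14\sum\alpha_k\beta_k$. In Steps 1--3 we take $\gamma=0$, so that $f_k=\frac{75}2(\zeta_k\omega_8+\zeta_k^*\omega_{-8})$.

\step{Step 1: An invariant subspace.}
Let $\beta=r_1\omega_1+r_2\omega_{-9}$ and $R=|r_1|^2+|r_2|^2$. Then $\av{D_k}=R$ and $\av{f_kD_k}=75\operatorname{Re}(r_1r_2)$. Hence
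\[
E[\beta]=\frac{75}{2R}\,\omega_{-8}\beta^*-\frac{75\operatorname{Re}(r_1r_2)}{R^2}\,\beta .
\]
This is again a combination of $\omega_1$ and $\omega_{-9}$. In particular $E[\beta_\sharp]=-3\omega_1+9\omega_{-9}=-\mathsf n\beta_\sharp$. So $\beta_\sharp$ is an equilibrium, and so is each
\[
\beta^\chi=3e^{i\chi}\omega_1+e^{-i\chi}\omega_{-9},\qquad\chi\in\mathbb R.
\]

\step{Step 2: The linearization at $\beta_\sharp$.}
In this step $\beta=\beta_\sharp$ and $E=E[\beta_\sharp]$. We have $\av{D_k}=10$ and $\alpha_k=\frac{15}4(\zeta_k\omega_8+\zeta_k^*\omega_{-8})-\frac94$. Therefore
\[
\alpha_k\beta_k=\zeta_k^*I+E+\zeta_kE^*+\zeta_k^2I^*,\qquad I=\tfrac{15}4(3\omega_{-7}+\omega_{-17}).
\]
The derivative of $\alpha_k$ in the direction $h$ is $-\frac15[\alpha_k(\beta_k,h)+(\alpha_k\beta_k,h)]$. Summing over the roots of unity gives
\begin{align*}
DE[\beta]h={}&-\tfrac94h+\tfrac{15}4\omega_{-8}h^*-\tfrac15\big[E\,(\beta,h)+\beta\,(E,h)\big]\\
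&-\tfrac1{10}\big[E^*\av{\beta h}+\beta^*\av{Eh}+I\av{\beta^*h^*}+\beta^*\av{Ih^*}\big].
\end{align*}
The linearization is $-\mathsf n\cH$ with $\cH=\mathsf n+DE[\beta]$. It has compact resolvent. In terms of the Fourier coefficients $h_n$, $n\ne0$, it splits into the following blocks.

\smallskip
(1) On $(\operatorname{Re}h_1,\operatorname{Re}h_{-9})$ and on $(h_{-1},h_9,h_{-7}^*,h_{-17}^*)$, the matrices of $\cH$ are
\[
\begin{pmatrix}\frac{47}{20}&-\frac{21}{20}\\[2pt]-\frac{21}{20}&-\frac{297}{20}\end{pmatrix},\qquad
\begin{pmatrix}-\frac{29}{20}&-\frac{12}5&\frac38&-\frac98\\[2pt]-\frac{12}5&\frac{99}{20}&-\frac98&\frac{27}8\\[2pt]\frac38&-\frac98&-\frac{37}4&0\\[2pt]-\frac98&\frac{27}8&0&-\frac{77}4\end{pmatrix}.
\]
In each matrix, the principal submatrix belonging to the positive frequency is positive. The one belonging to the negative frequencies is negative definite; for the second matrix this is the inequality $\frac{29}{20}>(\frac38)^2\frac4{37}+(\frac98)^2\frac4{77}$. Hence the symmetric part of $\operatorname{sgn}(\mathsf n)\cH$ is positive definite. So $\sum|h_n|^2/|n|$ decays exponentially, and both blocks are stable.

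(2) On $(\operatorname{Im}h_1,\operatorname{Im}h_{-9})$ the matrix of $-\mathsf n\cH$ is $\frac14\left(\begin{smallmatrix}5&15\\-135&-405\end{smallmatrix}\right)$. Its eigenvalues are $-100$ and $0$. The kernel is spanned by $h^0=\partial_\chi\beta^\chi|_{\chi=0}=3i\omega_1-i\omega_{-9}$.

(3) On $h_{-8}$ the eigenvalue is $-82$.

(4) The remaining coefficients form pairs $(h_n,h_m^*)$ with $n+m=-8$, including $n=m=-4$. The matrix of $-\mathsf n\cH$ is
\[
-\begin{pmatrix}n&0\\0&m\end{pmatrix}\begin{pmatrix}n-\frac94&\frac{15}4\\[2pt]\frac{15}4&m-\frac94\end{pmatrix}.
\]
Its trace is $-n^2-m^2-18<0$. Its determinant is $nm(nm+9)$, which is positive because $nm>0$ or $nm\le-20$.

\smallskip
Thus $0$ is a simple eigenvalue, and the rest of the spectrum lies in some half plane $\{\operatorname{Re}\lambda\le-c\}$.

\step{Step 3: The orbit of $\ell\beta_\sharp$.}
For real $r_1,r_2$, Step 1 gives
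\[
\dot r_1=-r_1+\Gamma r_2,\qquad\dot r_2=-81r_2+9\Gamma r_1,\qquad\Gamma=\frac{75(r_1^2-r_2^2)}{2R^2}.
\]
The vector field points into the sector $0<r_2<r_1$ along both sides. Orbits in the sector are bounded, since $\dot R\le-2R+C$. They also stay away from the origin. Indeed, $9r_1^2-r_2^2+r_1r_2$ is comparable to $R$ in the sector, and its derivative is
\[
-18r_1^2+162r_2^2-82r_1r_2+\Gamma(9r_1^2+r_2^2).
\]
This is positive if $r_2\ge0.9r_1$. If $r_2\le0.9r_1$, it is at least $3-CR$.

The only equilibrium in the sector is $(3,1)$, and it is a sink by Step 2. The divergence of the vector field is
\[
-82+75r_1r_2(12r_2^2-28r_1^2)R^{-3}<0,
\]
so there is no periodic orbit. By the Poincar\'e--Bendixson theorem, the orbit of $(3\ell,\ell)$ converges to $(3,1)$. Along it $\av{(\beta\cdot k)^2}=\frac12R|k|^2$.

\step{Step 4: Small $\gamma>0$.}
The map $\beta(z)\mapsto\beta(-z)^*$ preserves $\cF$ and commutes with $\mathsf n$. So functions with real Fourier coefficients form an invariant subspace. This subspace does not contain $h^0$, and $\beta_\sharp$ is a sink in it when $\gamma=0$. The implicit function theorem gives the equilibrium $\beta_\infty$. Within the subspace it attracts an $H^1$-neighbourhood of $\beta_\sharp$ that does not depend on $\gamma$. Step 3, continuous dependence and parabolic regularity now give (ii) and (iii).

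It remains to follow the simple eigenvalue $\lambda(\gamma)$ with $\lambda(0)=0$. Its eigenfunction satisfies $D^2\cF(\beta_\infty)h=-\lambda\mathsf n^{-1}h$. Differentiate at $\gamma=0$ and pair with $h^0$. With $\dot\beta=\partial_\gamma\beta_\infty|_{\gamma=0}$ this gives
\[
-\lambda'(0)\,(\mathsf n^{-1}h^0,h^0)=D^2\cF_1(h^0,h^0)+D^3\cF_0(h^0,h^0,\dot\beta),\qquad\cH\dot\beta=-\operatorname{grad}\cF_1 .
\]
Differentiating $\operatorname{grad}\cF_0(\beta^\chi)=0$ twice in $\chi$ gives $D^3\cF_0(h^0,h^0,\cdot)=-\cH\,\partial_\chi^2\beta^\chi|_{\chi=0}$. So the right side of the first identity equals $\partial_\chi^2[\cF_1(\beta^\chi)]$ at $\chi=0$. We have $\cF_1(\beta^\chi)=-\frac3{20}\cos2\chi$ and $(\mathsf n^{-1}h^0,h^0)=\frac{80}9$. Hence $\lambda'(0)=-\frac{27}{400}<0$, which proves (i).
\end{proof}

From now on we fix $\ell=1/(2M)$, and we fix $\gamma$ so small that Proposition~\ref{mf} holds and $\|\beta_\infty\|_0\ge\frac34\|\beta_\sharp\|_0$. Constants may depend on $M$, $\gamma$ and $q$.

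\section{Uniform bounds on solutions}\label{S4}

Let $\beta^0(\tau)$ be either $\beta_\ell(\tau)$ or the constant $\beta_\infty$. Put
\[
v^0=v[\beta^0],\qquad b^0=b[\beta^0],\qquad U^0=(v^0,b^0,0,\beta^0,0).
\]
All derivatives of $U^0$ in $(\tau,y,z)$ are bounded. Define
\[
d(U)=\|v-v^0\|_6+\|(b-b^0,T,\beta-\beta^0,\Theta)\|_8 .
\]
We compare a solution $U$ with a reference state $\tilde U$. Write
\[
(w,a,\phi,h,\Phi)=U-\tilde U,\qquad g=H-\tilde H=h+\delta a.
\]
Two cases are treated together, each on some time interval.

\step{Case I.} Here $s\in\{7,8,9\}$, $\mu>0$ and $\tilde U=U^0$. The state $U$ is a smooth solution with $d(U)\le\rho$. We allow an additional time independent force in \eqref{r1}, of size $O(\sigma)$ in $H^{10}$. Put $r=\sigma^{1/2}$.

\step{Case II.} Here $s=5$, and $U,\tilde U$ are strong solutions with the same $\mu\in[0,\sigma]$. We assume $d(\tilde U)\le\rho$ and $\|(a,\phi,h,\Phi)\|_6\le2\rho$. Put $r=0$.

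\medskip
In both cases
\begin{equation}\label{ref}
\|\tilde v-v^0\|_{s+1}+\|(\tilde b-b^0,\tilde T,\tilde\beta-\beta^0,\tilde\Theta)\|_{s+2}+\|\partial_t(\tilde b,\tilde\beta)\|_{s-2}\lesssim\rho,\qquad\|\nabla\tilde H\|_s\lesssim\delta .
\end{equation}
In Case II the bound on the time derivatives follows from \eqref{r2}, \eqref{r4} and $\Delta_yb^0+\beta^0\cdot\nabla v^0=0$.

Let $v^h$ and $b^h$ be the derivatives of $v[\cdot]$ and $b[\cdot]$ at $\beta^0$ in the direction $h$. They are trigonometric polynomials in $y$. The field $v^h$ is divergence free and independent of $z$. We have $\|v^h\|_j\lesssim\|h\|_0$ and $\|b^h\|_j\lesssim\|h\|_j$. Differentiating the definition of $b[\beta]$ and the identities of Lemma~\ref{cell} gives
\begin{equation}\label{lincell}
\begin{gathered}
-\Delta_yb^h=\beta^0\cdot\nabla v^h+h\cdot\nabla v^0,\qquad\Q(\beta^0\cdot\nabla b^h+h\cdot\nabla b^0)=0,\\
\overline{v^h\times b^0+v^0\times b^h}=DE[\beta^0]h.
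\end{gathered}
\end{equation}
Define the remainders $V=w-v^h$ and $A=a-b^h$, and the quantities
\[
X=\|V\|_{s,-},\qquad Y=\|\nabla A\|_s,\qquad W=\|\nabla\phi\|_s,\qquad Z=\|(h,\Phi)\|_{s+1},
\]
\[
X_0=\|(-\Delta_y)^{(s-1)/2}\av V\|_0\lesssim X.
\]

\begin{proposition}\label{main}
In Cases I and II there are quantities
\[
\cE_s\simeq\|A\|_s^2+\|\phi\|_s^2+\mu X_0^2,\qquad\cQ_s\simeq\|(h,\Phi)\|_s^2,
\]
and a constant $c>0$, all uniform in $N$, $\mu$ and $t$, such that for a.e.\ $t$
\begin{align}
X&\lesssim X_0+\rho(Y+W+Z)+r,\label{e1}\\
\mu\tfrac d{dt}X_0^2+cX^2&\lesssim Y^2+W^2+\rho^2Z^2+r^2,\label{e2}\\
\tfrac d{dt}\cE_s+c(X^2+Y^2+W^2)&\lesssim\rho^2Z^2+r^2,\label{e3}\\
\tfrac d{dt}(\cE_s+\e^{-2}\cQ_s)+c(X^2+Y^2+W^2+Z^2)&\lesssim r^2.\label{e4}
\end{align}
\end{proposition}

\begin{proof}
Throughout, $\er=\rho(X+Y+W+Z)+r$.

\step{Step 1: Equations for the remainders.}
Subtracting the equations, we get
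\begin{align}
(\e\sigma)^{-1}e_3\times w+\nabla p-\mu\Delta w&=H\cdot\nabla a+g\cdot\nabla\tilde b+\e(a_3\beta'+\tilde b_3h')+\phi e_3+R_1,\label{d1}\\
\partial_ta-\Delta a&=\Pi(H\cdot\nabla w+g\cdot\nabla\tilde v-w\cdot\nabla H-\tilde v\cdot\nabla g)+R_2,\label{d2}\\
\partial_t\phi-q\Delta\phi&=-\Pi\big(w\cdot\nabla(\sigma\vt_S+\delta T)+\delta w_3\Theta'+\delta\tilde v\cdot\nabla\phi+\delta\tilde v_3\Phi'\big)+R_3,\label{d3}\\
\partial_\tau h-h''&=e_3\times(\overline{w\times b+\tilde v\times a})',\label{d4}\\
\partial_\tau\Phi-q\Phi''&=-\big(\overline{w_3(\sigma\vt_S+\delta T)+\delta\tilde v_3\phi}+R_4\big)'.\label{d5}
\end{align}
In Case II the residuals $R_i$ vanish. In Case I, Lemma~\ref{cell} gives
\[
R_1=\beta^0\cdot\nabla b^0+\vt^{(1)}e_3+O(\sigma)\quad\text{in }H^{10},
\]
and $\partial_tR_1,R_2,R_3,R_4$ are $O(\sigma)$ in $H^9$. So in both cases
\begin{equation}\label{res}
\sigma^{1/2}\|R_1\|_{s,+}+\|\Q R_1\|_{s,+}+\|(\partial_tR_1,R_2,R_3,R_4)\|_s\lesssim r.
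\end{equation}
Since $e_3\times v^h$ is a gradient, \eqref{lincell} turns \eqref{d1}, \eqref{d2} and \eqref{d4} into
\begin{align}
(\e\sigma)^{-1}e_3\times V+\nabla p-\mu\Delta V&=H\cdot\nabla A+F,\qquad F=F_0+\phi e_3+F_1+R_1,\label{V}\\
\partial_tA-\Delta A&=\Pi(H\cdot\nabla V)+G,\label{A}\\
\partial_\tau h&=h''+e_3\times(DE[\beta^0]h+E_1)'.\label{h}
\end{align}
Here $F_0=\beta^0\cdot\nabla b^h+h\cdot\nabla b^0$, so that $\Q F_0=0$, and
\begin{align*}
F_1={}&(H-\beta^0)\cdot\nabla b^h+h\cdot\nabla(\tilde b-b^0)+\delta a\cdot\nabla\tilde b+\e(a_3\beta'+\tilde b_3h')+\mu\Delta v^h,\\
G={}&\Pi\big((H-\beta^0)\cdot\nabla v^h+h\cdot\nabla(\tilde v-v^0)+\delta a\cdot\nabla\tilde v-w\cdot\nabla H-\tilde v\cdot\nabla g\big)\\
&+\e^2(\partial_z^2b^h-\partial_\tau b^h)+R_2,\\
E_1={}&\overline{V\times\tilde b+\tilde v\times A+v^h\times(\tilde b-b^0)+(\tilde v-v^0)\times b^h+w\times a}.
\end{align*}

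\step{Step 2: Bounds on the forcing terms.}
By \eqref{dual} and the bounds on $v^h$ and $b^h$,
\begin{gather*}
\|w\|_{s,-}\lesssim X+Z,\qquad\|a\|_{s,+}+\|g\|_{s,+}\lesssim Y+Z,\qquad\|\phi\|_{s,+}\lesssim W,\\
\|\nabla g\|_s\lesssim\delta(Y+Z),\qquad\|\nabla b^h\|_{s,+}\lesssim Z.
\end{gather*}
In the terms above, expand $H=\tilde H+g$, $\beta=\tilde\beta+h$, $T=\tilde T+\phi$ and $\Theta=\tilde\Theta+\Phi$. The products of two differences that occur are
\begin{align*}
&g\cdot\nabla b^h,\ \ a_3h'&&\text{in the norm }\|\cdot\|_{s,+},\\
&g\cdot\nabla v^h,\ \ w\cdot\nabla g,\ \ w\cdot\nabla\phi,\ \ w_3\Phi',\ \ w\times a,\ \ w_3\phi&&\text{in the norm }\|\cdot\|_{s,-}.
\end{align*}
Each of these is $O(\er)$. In Case I this follows from the first inequality in \eqref{tame}, because all differences are $O(\rho)$ in $H^6$. In Case II it follows from the second inequality in \eqref{tame}, because one factor in each product is $O(\rho)$ in the relevant norm.

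The other products contain one difference and one reference quantity. Apart from $F_0$ and the first two terms of $E_1$, each carries a factor $O(\rho)$, either explicitly or by \eqref{ref}. Using \eqref{dual} for the averages in $y$, we obtain
\begin{equation}\label{forc}
\|F_0\|_{s,+}\lesssim Z,\qquad\|F_1\|_{s,+}\lesssim\er,\qquad\|E_1\|_s\lesssim X+Y+\er .
\end{equation}
By \eqref{h}, $\|\partial_\tau h\|_{s-1}\lesssim X+Y+Z+\er$. The same bound then holds for $\partial_\tau b^h$, $\partial_\tau v^h$ and $\partial_z^2b^h$ in $H^{s-1}$. Using both upper bounds in \eqref{star}, we get
\begin{equation}\label{Gb}
\|G\|_{s,*}\lesssim\er .
\end{equation}
Likewise, the right side of \eqref{d3} is $O(\er)$ in $\|\cdot\|_{s,*}$, and the bracket in \eqref{d5} is $O(\er)$ in $H^s$. Hence
\begin{equation}\label{temp}
\tfrac d{dt}\|\phi\|_s^2+qW^2\lesssim\er^2,\qquad\|\partial_t\phi\|_{s-2}\lesssim W+\er,\qquad\tfrac d{d\tau}\|\Phi\|_s^2+c\|\Phi\|_{s+1}^2\lesssim\er^2 .
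\end{equation}

\step{Step 3: The ageostrophic velocity.}
As in Step 2, $\|H\cdot\nabla A\|_s\lesssim Y+\er$. Since $\sigma^{1/2}\le\rho$, \eqref{res} and \eqref{forc} give
\[
\sigma^{1/2}\big(\|H\cdot\nabla A\|_s+\|F\|_{s,+}\big)\lesssim\er,\qquad\|\Q F\|_{s,+}\lesssim W+\er .
\]
Lemma~\ref{cor} applied to \eqref{V} yields
\begin{equation}\label{ageo}
\|V^\circ\|_{s,-}\lesssim\sigma^{1/2}\er .
\end{equation}
This proves \eqref{e1}. Since $(F,V)_s=(\Q F,\av V)_s+(F,V^\circ)_s$, it also gives
\begin{equation}\label{work}
|(F,V)_s|+|(F,V)_0|\lesssim(W+\er)X+\er^2 .
\end{equation}

\step{Step 4: The geostrophic velocity.}
In both cases $a$, $g$, $h$ and $H-\beta^0$ are $O(\rho)$ in $H^{s-1}$, and $H^{s-3}$ is an algebra. By \eqref{A}, \eqref{Gb} and \eqref{ageo},
\begin{equation}\label{dta}
\partial_ta=\beta^0\cdot\nabla\av V+K_1,\qquad\|K_1\|_{s-2}\lesssim\|\nabla A\|_{s-1}+\er .
\end{equation}
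Consequently
\[
\|\partial_ta\|_{s-2}\lesssim X+Y+\er,\qquad\|\partial_tg\|_{s-2}+\|\partial_th\|_{s-2}\lesssim\er .
\]
Apply $\Q$ to \eqref{d1} and differentiate in time. This gives
\[
-\mu\Delta\partial_t\av V=\Q(\beta^0\cdot\nabla\partial_ta+K_2),
\]
where
\begin{align*}
K_2={}&(H-\beta^0)\cdot\nabla\partial_ta+(\partial_t\tilde H+\partial_tg)\cdot\nabla a+\partial_t\big(g\cdot\nabla\tilde b+\e a_3\beta'+\e\tilde b_3h'\big)\\
&+\partial_t\phi\,e_3+\partial_tR_1+\mu\Delta\partial_tv^h .
\end{align*}
The bounds just obtained, with \eqref{ref}, \eqref{res} and \eqref{temp}, give $\|K_2\|_{s-3}\lesssim W+\er$.

Now insert \eqref{dta}. The operator $\Q(\beta^0\cdot\nabla)^2$ acts on $\av V$ as the Fourier multiplier $-\av{(\beta^0\cdot k)^2}$, which is at most $-c|k|^2$ by \eqref{nondeg}. Pair the equation with $(-\Delta_y)^{s-2}\av V$ to get
\[
\tfrac\mu2\tfrac d{dt}X_0^2+cX_0^2\lesssim X_0\big(\|K_1\|_{s-2}+\|K_2\|_{s-3}\big).
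\]
With \eqref{ageo} we obtain
\begin{equation}\label{geo}
\mu\tfrac d{dt}X_0^2+cX^2\lesssim\|\nabla A\|_{s-1}^2+W^2+\er^2 .
\end{equation}
This implies \eqref{e2}. It is valid also for $\mu=0$, when no time derivative of $V$ is taken. Note that $A$ appears on the right with one derivative less than in $Y$.

\step{Step 5: The magnetic energy.}
Pair \eqref{V} with $V$ and \eqref{A} with $A$ in $H^s$, and add. The Coriolis and pressure terms vanish, and the viscous term has a favourable sign.

We bound the coupling terms by Lemma~\ref{comm}. In Case II we have $\|H\|_{s,+}\lesssim1$, so they are $O(XY)$. In Case I we have $\|H\|_{s,+}\lesssim1+Y+Z$ and $\|V\|_4+\|\nabla A\|_3\lesssim\rho$, so they are $O(XY+\er(X+Y))$. With \eqref{Gb} and \eqref{work} this gives
\begin{equation}\label{high}
\tfrac d{dt}\|A\|_s^2+Y^2\lesssim X^2+W^2+\er^2 .
\end{equation}
In $L^2$ the coupling terms cancel exactly, so
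\begin{equation}\label{low}
\tfrac d{dt}\|A\|_0^2+\|\nabla A\|_0^2\lesssim(W+\er)(X+Y)+\er^2 .
\end{equation}
Add a large multiple $C_1$ of \eqref{geo} to \eqref{high}, and use $\|\nabla A\|_{s-1}^2\le\varsigma Y^2+C_\varsigma\|\nabla A\|_0^2$ with $\varsigma$ small. The result is
\[
\tfrac d{dt}\big(\|A\|_s^2+C_1\mu X_0^2\big)+\tfrac12(X^2+Y^2)\lesssim\|\nabla A\|_0^2+W^2+\er^2 .
\]
Add a large multiple $C_2$ of \eqref{low} and apply Young's inequality. Then add a large multiple $C_3$ of the first inequality in \eqref{temp}. For
\[
\cE_s=\|A\|_s^2+C_1\mu X_0^2+C_2\|A\|_0^2+C_3\|\phi\|_s^2
\]
we obtain $\frac d{dt}\cE_s+c(X^2+Y^2+W^2)\lesssim\er^2$. The constants do not depend on $N$, so for large $N$ this gives \eqref{e3}.

\step{Step 6: The mean fields.}
By \eqref{h} and interpolation,
\[
\tfrac d{d\tau}\|h\|_s^2+c\|h\|_{s+1}^2\lesssim\|h\|_0^2+\|E_1\|_s^2 .
\]
By Proposition~\ref{mf}(i), the analytic semigroup $e^{\tau\cL}$ decays exponentially on mean zero functions in $L^2$. So $J(h)=\int_0^\infty\|e^{\tau\cL}h\|_0^2\,d\tau$ is a bounded quadratic form. With $m(\tau)=\|\beta^0(\tau)-\beta_\infty\|_1$, equation \eqref{h} gives
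\[
\tfrac d{d\tau}J(h)+\tfrac12\|h\|_0^2\lesssim m\|h\|_s^2+\|E_1\|_s^2 .
\]
The function $m$ is integrable. For suitable large constants $C_4,C_5$ put
\[
\tilde\cQ=e^{-C_5\int_0^\tau m}\big(\|h\|_s^2+C_4J(h)\big)+\|\Phi\|_s^2\simeq\|(h,\Phi)\|_s^2 .
\]
By \eqref{forc} and \eqref{temp},
\[
\e^{-2}\tfrac d{dt}\tilde\cQ+cZ^2=\tfrac d{d\tau}\tilde\cQ+cZ^2\lesssim X^2+Y^2+\er^2 .
\]
Let $\cQ_s=c_1\tilde\cQ$ with $c_1$ small and fixed, and add \eqref{e3}. For $\rho^2\ll c_1$ this gives \eqref{e4}.
\end{proof}

Since $\overline A=0$, $\overline\phi=0$ and $\mu\le1$, we have
\begin{equation}\label{coer}
\cE_s\lesssim X^2+Y^2+W^2,\qquad\cE_s+\e^{-2}\cQ_s\lesssim\e^{-2}(X^2+Y^2+W^2+Z^2).
\end{equation}

\section{The existence of an attracting dynamo}\label{S5}

\subsection{Global solutions}

\begin{definition}\label{data}
Let $\cU^\nu[\beta^0]$ be the set of initial data such that, at $t=0$,
\[
\|(b-b^0,T,\beta-\beta^0,\Theta)\|_9<\sigma^{1/3},\qquad\Q\mathfrak F(U)=-\mu\Delta\xi
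\]
for some $\xi=\Q\xi$ with $\|\xi-\av{v^0}\|_8<\sigma^{1/3}$. We set $\cU^\nu=\cU^\nu[\beta_\ell]\cup\cU^\nu[\beta_\infty]$.
\end{definition}

For $\mu=0$ the second condition is exactly \eqref{taylor}. For $\mu>0$ it says that the initial geostrophic velocity $\av v=\xi$ is close to $\av{v^0}$, which is an open condition on the data.

\begin{lemma}\label{nonempty}
The set $\cU^\nu[\beta^0]$ is nonempty for every $\nu\in[0,\nu_0]$. It contains data that depend continuously on $\nu\in[0,\nu_0]$.
\end{lemma}
\begin{proof}
All quantities are taken at $t=0$. Let $\beta=\beta^0$ and $T=\Theta=0$. We seek
\[
b=\mathbb P(b^0+K\omega),\qquad K\omega=(-\Delta_y)^{-1}(\beta^0\cdot\nabla\omega),\qquad\omega=\Q\omega,\quad\|\omega\|_8\le1 .
\]
The operator $K$ is bounded from $H^8$ to $H^9$. The divergences of $b^0$ and $K\omega$ carry a factor $\e$, so $\mathbb P$ changes these fields by $O(\e)$ in $H^9$.

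By Lemma~\ref{cell} and $\av{\vt^{(0)}}=0$, the equation $\Q\mathfrak F(U)=-\mu\Delta\av{v^0}$ takes the form
\[
-\Q(\beta^0\cdot\nabla K\omega)=\mathcal R(\omega).
\]
On the unit ball of $H^8$ the map $\mathcal R$ is $O(\sigma)$, with Lipschitz constant $O(\delta)$. The left side is the Fourier multiplier $\av{(\beta^0\cdot k)^2}/|k|^2\ge c$. The contraction principle gives a solution with $\|\omega\|_8\lesssim\sigma$, continuous in $\mu$.
\end{proof}

The same argument applies after an arbitrary perturbation of $(H,T,\Theta)$ that changes $(b,T,\beta,\Theta)$ by $O(\sigma)$ in $H^9$ and keeps $H$ divergence free. So $\cU^0$ is infinite dimensional.

\begin{proposition}\label{global}
Every datum in $\cU^\nu[\beta^0]$, $0\le\nu\le\nu_0$, generates a unique global strong solution, and $d(U(t))\lesssim\sigma^{1/3}$ for a.e.\ $t\ge0$.
\end{proposition}

\begin{proof}
\step{Case 1: $\mu>0$.}
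Equation \eqref{r1} determines $v$ from $(H,\vt)$ with a gain of one derivative. The remaining system is semilinear parabolic. It has a unique local solution, continuous in $H^9$ and smooth for $t>0$, which continues as long as the $H^8$ norm stays bounded.

Take $\tilde U=U^0$. Lemma~\ref{cor} applied to \eqref{d1} gives $\|w^\circ(0)\|_6\lesssim\sigma$. Hence $d(U(0))\lesssim\sigma^{1/3}<\rho$. Consider the maximal interval on which $d(U)\le\rho$. There Case I of Proposition~\ref{main} applies, with $r^2=\sigma$. Initially $\cE_9$ and $\cQ_9$ are $O(\sigma^{2/3})$. We use the proposition three times.

First take $s=9$. By \eqref{e4} and \eqref{coer}, $\cE_9+\e^{-2}\cQ_9\lesssim\e^{-2}\sigma^{2/3}$. Therefore
\[
\|(h,\Phi)\|_9\lesssim\sigma^{1/3}.
\]
Next take $s=8$. Now $Z\lesssim\sigma^{1/3}$ at every time, so \eqref{e3} and \eqref{coer} give
\[
\|(A,\phi)\|_8\lesssim\sigma^{1/3}.
\]
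Finally take $s=7$. Now $Y+W+Z\lesssim\sigma^{1/3}$ at every time. So \eqref{e2} gives $\mu\frac d{dt}X_0^2+cX_0^2\lesssim\sigma^{2/3}$, and hence $X_0\lesssim\sigma^{1/3}$ uniformly in $\mu$. By \eqref{e1}, $\|V\|_6\lesssim\sigma^{1/3}$.

Thus $d(U)\le C\sigma^{1/3}\le\rho/2$. The interval is therefore $[0,\infty)$.

\step{Case 2: $\mu=0$.}
For $\mu'\in(0,\sigma]$, solve the system with viscosity $\mu'$ and the given datum, after adding the force $-\mu'\Delta\av{v^0(0)}$ to the right side of \eqref{r1}. Since $\Q\mathfrak F(U(0))=0$, the initial geostrophic velocity is $\av{v^0(0)}$. The argument of Case 1 gives global solutions with $d\lesssim\sigma^{1/3}$.

By the equations, $(H,\vt)$ is Lipschitz in time with values in $H^5$, uniformly in $\mu'$. Along a sequence $\mu'\to0$, the pair $(H,\vt)$ converges in $C_{\rm loc}([0,\infty);H^7)$ and $v$ converges weak-$*$ in $L^\infty_tH^6$. The equations are affine in $v$, so the limit is a strong solution with $\mu=0$. It obeys the same bound.

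Call this solution $\tilde U$, and let $U$ be any strong solution that agrees with it up to a time $t_1\ge0$. By continuity in $H^6$, Case II applies on a short interval after $t_1$. There \eqref{e4} gives $U=\tilde U$. This proves uniqueness.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
We have $H-\beta^0=(\beta-\beta^0)+\delta b$. By Proposition~\ref{global} this is $O(\sigma^{1/3})=O(N^{-1/12})$ in $L^\infty$. Returning to the original variables gives the claim. \qed

\subsection{Proof of Theorem~\ref{T1}}
Fix $N$ large. Let $d_\infty$ denote the distance $d$ for the choice $\beta^0\equiv\beta_\infty$. Constants written $C_N$ may depend on $N$ but not on $\mu$.

\step{Step 1: Contraction.}
Let $U,\tilde U$ be strong solutions with the same $\mu$ and with $d_\infty\le\rho$ for $t\ge t_0$. Case II applies. By \eqref{e4} and \eqref{coer}, for $t\ge t_0$,
\begin{equation}\label{contr}
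\|(a,\phi,h,\Phi)(t)\|_5\le C_Ne^{-c\e^2(t-t_0)}\big(\|(a,\phi,h,\Phi)(t_0)\|_5+\mu^{1/2}\|w(t_0)\|_4\big).
\end{equation}
Interpolating with the $H^8$ bound shows that $Y+W+Z$ decays exponentially. By \eqref{e2} and \eqref{e1}, so does $\|w\|_4$. The rates and constants are uniform in $\mu\in[0,\sigma]$.

\step{Step 2: The steady state.}
Let $U$ start in $\cU^\nu$. By Propositions~\ref{mf} and \ref{global}, there is a time $t_0$, independent of $\mu$ and of the datum, such that $d_\infty(U(t))\lesssim\sigma^{1/3}$ for $t\ge t_0$. For data in $\cU^\nu[\beta_\infty]$ we may take $t_0=0$.

Apply Step 1 to $U(t)$ and $U(t+t')$, for all $t'>0$. We find that $U(t)$ converges exponentially to a limit $U^\mu_\infty$. This limit is a steady solution with $d_\infty(U^\mu_\infty)\lesssim\sigma^{1/3}$. By Step 1 it is the only steady solution with $d_\infty\le\rho$. In particular it does not depend on the datum. Its magnetic field satisfies $H=\beta_\infty+O(\sigma^{1/3})$, so $\|B^\nu_\infty\|_{L^2}$ is bounded below independently of $\nu$.

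For data in $\cU^\nu[\beta_\ell]$ we have
\[
\|H(0)\|_0\le\frac1{2M}\|\beta_\sharp\|_0+O(\sigma^{1/3}),\qquad\text{while}\qquad\|\beta_\infty\|_0\ge\frac34\|\beta_\sharp\|_0 .
\]
With Lemma~\ref{nonempty}, this proves (c).

For data in $\cU^\nu[\beta_\infty]$, \eqref{decay} is \eqref{contr} with $t_0=0$ and $\tilde U=U^\mu_\infty$. For data in $\cU^\nu[\beta_\ell]$, the bracket in \eqref{decay} is bounded below independently of $\nu$. So \eqref{decay} follows from the uniform exponential convergence and the uniform bounds on $[0,t_0]$. Together with Proposition~\ref{global} and the decay of $\|w\|_4$, this proves (b).

\step{Step 3: The steady state lies in $\cU^\nu$.}
For $\mu>0$ the steady state is smooth, by elliptic regularity. Apply \eqref{e4} in Case I with $s=9$ and $\beta^0\equiv\beta_\infty$. The time derivative vanishes, so $X+Y+W+Z\lesssim\sigma^{1/2}$. Hence
\[
\|v-v^0\|_8+\|(b-b^0,T,\beta-\beta_\infty,\Theta)\|_9\lesssim\sigma^{1/2}\ll\sigma^{1/3},
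\]
and the steady state belongs to $\cU^\nu[\beta_\infty]$.

As $\mu\to0$, every weak limit of $U^\mu_\infty$ is a steady solution with $\mu=0$ that obeys the same bound. By the uniqueness in Step 2, it is $U^0_\infty$. So the bound holds for $\mu=0$ as well. The openness in (a) is immediate from Definition~\ref{data}. \qed

\subsection{Proof of Theorem~\ref{T2}}
Step 3 above and Rellich's theorem show that $U^\mu_\infty\to U^0_\infty$ in $H^5$.

Now let the data converge. The solutions are bounded as in Proposition~\ref{global}, uniformly in $\nu$. As in Case 2 of its proof, every sequence $\nu\to0$ has a subsequence along which $(B^\nu,\theta^\nu)$ converges in $H^7$, locally uniformly in time, to a strong solution with $\nu=0$ and the limiting datum. That solution is unique, so the whole family converges on every interval $[0,t_1]$. For $t\ge t_1$, \eqref{decay} gives
\[
\|(B^\nu,\theta^\nu)(t)-(B^0,\theta^0)(t)\|_{H^5}\le Ce^{-ct_1}+\|(B^\nu_\infty,\theta^\nu_\infty)-(B^0_\infty,\theta^0_\infty)\|_{H^5},
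\]
with $C$ and $c$ independent of $\nu$. Letting $\nu\to0$ and then $t_1\to\infty$ completes the proof. \qed

\end{document}
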